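\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{defin}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Gn}{\mathcal{G}}
\newcommand{\De}{\mathcal{D}}
\newcommand{\Fa}{\mathcal{F}}
\newcommand{\Bu}{\mathcal{B}}
\newcommand{\s}{\mathsf{s}}

\title{Dirichlet walks with negative weights:\\ infinite loops and order in the quantum XXZ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The formula that makes Dirichlet environments invariant under time reversal still makes sense when the weights are negative integers. It then describes a walk that draws its edges without replacement, or equivalently a model of random loops. We prove that in dimension $d\geq 3$ this walk is transient with high probability when the weights are large in absolute value. The weights need no symmetry other than null divergence, and the underlying estimate holds for any positive loop weight. We deduce that the quantum XXZ model with large spin $S$ breaks its continuous symmetry in the whole easy-plane range $-1<\Delta<1$. This holds up to temperatures of order $S^2$ for $d\geq 3$, and in the ground state for $d\geq 2$. The couplings need not be translation invariant, and the result includes the range $0<\Delta<1$, where reflection positivity is not available.
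\end{abstract}

\section{Introduction and results}
\subsection{Introduction}

Very little can be computed for a random walk in random environment in dimension $d\geq 2$. Dirichlet environments are an exception, because reversing time in a Dirichlet environment with null divergence gives another Dirichlet environment (\cite{Sabot}, \cite{Survey}). This is how Sabot proved transience in dimension $d\geq 3$. Poudevigne-Auboiron \cite{Poud} showed that, on sufficiently connected graphs, no other random environment with independent sites has an independent time reversal. His proof solves the equations satisfied by the moments. The solutions are ratios of rising factorials whose parameters are a priori real numbers, and negative integer parameters have to be discarded (\cite[Lemma 2.2.3]{Poud}).

These parameters nevertheless define a walk, which is still invariant under time reversal. Instead of reinforcing the edges it crosses, it uses them up. We ask whether Sabot's theorem holds for this walk. The difficulty is that there is no environment behind it, and that it can disconnect the graph on which it moves. It is a model of random loops, of the same kind as the interchange process \cite{Toth}, the Lorentz mirror model and the network models of \cite{BCC}. The closest result we know is that of Elboim and Sly \cite{ES}, who proved that the interchange process has infinite cycles in dimension $d\geq 5$. The mirror walk is diffusive over long times in dimension $d\geq 4$ \cite{EGH}, and reflection positivity gives long loops in some models with an integer loop weight \cite{QT}.

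Random loops also represent quantum spin systems (\cite{Toth}, \cite{AN}, \cite{Nach}, \cite{Uel}), and there infinite loops mean that a continuous symmetry is broken. For the XXZ model with anisotropy $\Delta$, order has been proved by reflection positivity (\cite{DLS}, \cite{KLS}, \cite{KK}, \cite{Uel}). That method needs translation invariant couplings and, with the convention used below, $\Delta\leq 0$. The isotropic ferromagnet $\Delta=1$ was recently settled for every spin \cite{OAI}. We know of no proof of order for $0<\Delta<1$, whatever the spin.

We prove transience for large negative weights in dimension $d\geq 3$, and order for all $-1<\Delta<1$ when the spin is large. The proof has three steps.
\begin{itemize}
\item Once the finite loops are revealed, the remaining paths end where a simple random walk on the remaining edges would. This is a form of the BEST theorem \cite{BEST}, whose links with random walks are also used in \cite{HLT} and \cite{HH}.
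\item Edges that are well connected to the boundary through the long paths are therefore unlikely to lie on finite loops. We prove this for many edges at once.
\item Any obstruction to good connectivity contains many defects that are themselves well connected. We find them with binary trees of cubes, a device used for random interlacements in \cite{Szn} and \cite{Rath}.
\end{itemize}
A Peierls argument then concludes. It never requires showing that the walk is diffusive.

\subsection{Definitions and statement of the results}

We start with the finite graphs on which the loops live.
\begin{defin}
A network consists of a finite set $V$ of vertices, an additional point $\partial$, and a finite set $E$ of directed edges. Each edge $e$ has a tail $e^-$ and a head $e^+$ in $V\cup\{\partial\}$, and multiple edges are allowed. We always require null divergence: each $v\in V$ is the head of as many edges as it is the tail of. This number is written $n(v)$. The edges with tail $\partial$ are called sources, and those with head $\partial$ are called sinks.
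\end{defin}
\begin{defin}
A pairing $\sigma$ is the choice, for each $v\in V$, of a bijection from the edges with head $v$ to the edges with tail $v$. It splits $E$ into loops and into strands that go from a source to a sink. An edge is closed if it lies on a loop, and open otherwise. Let $\ell(\sigma)$ be the number of loops. For $\theta>0$, $\Prob_\theta$ is the law on pairings proportional to $\theta^{\ell(\sigma)}$.
\end{defin}
If $G$ is a locally finite directed multigraph with null divergence and $W$ is a finite set of vertices, we get a network $G_W$ by merging the other vertices into $\partial$ and keeping the edges that touch $W$. The same definitions apply to an undirected multigraph with even degrees. A pairing is then a perfect matching of the half-edges at each vertex.

\begin{defin}
The walk without replacement on a directed multigraph $G$ leaves its current vertex along an edge chosen uniformly among the outgoing edges it has not yet used. It stops if there is no such edge.
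\end{defin}
Suppose that there are $n(x,y)$ edges from $x$ to $y$, and write $H(a,m)=a(a+1)\cdots(a+m-1)$. Consider a sequence of vertices that makes $m(x,y)\leq n(x,y)$ steps from $x$ to $y$, and $m(x)$ steps from $x$ in total. The walk follows it with probability
\[
\frac{\prod_{x,y}H(-n(x,y),m(x,y))}{\prod_x H(-n(x),m(x))}.
\]
This is the annealed law of the walk in Dirichlet environment with weights $-n(x,y)$.

\begin{theo}\label{th:walk}
Let $\theta,\eta>0$. There exists $k_0(\theta,\eta)$ with the following property. Let $G$ be a locally finite multigraph such that:
\begin{itemize}
\item $G$ is directed with null divergence, or undirected with even degrees,
\item its vertex set contains $\Z^3$,
\item any two neighbouring sites of $\Z^3$ are joined by at least $k_0$ edges, in either direction.
\end{itemize}
Then for every finite $W$ and every edge $e$ with an endpoint in $W\cap\Z^3$,
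\[
\Prob_\theta(e\text{ is closed in }G_W)\leq\eta .
\]
Moreover, if $G$ is directed and $\theta=1$, then with probability at least $1-\eta$ the walk without replacement started at $0$ never stops and visits each vertex finitely many times.
\end{theo}
The other vertices and edges of $G$ are arbitrary. In particular the theorem applies to $\Z^d$ for every $d\geq 3$.

We now describe the quantum model. Each site $x$ of a finite set $\Lambda\subset\Z^d$ carries operators $S_x^1,S_x^2,S_x^3$ of spin $S\in\{\frac12,1,\frac32,\dots\}$. The spins outside $\Lambda$ are frozen along the first axis.
\begin{defin}
The XXZ Hamiltonian is
\[
H_\Lambda=-\sum_{\{x,y\}\subset\Lambda}J_{xy}\left(S_x^1S_y^1+S_x^2S_y^2+\Delta_{xy}S_x^3S_y^3\right)-\sum_{x\in\Lambda,\ y\notin\Lambda}J_{xy}\,S\,S_x^1,
\]
where the sums run over nearest-neighbour bonds and $J_{xy}>0$. We write $\langle\cdot\rangle_{\Lambda,\beta}$ for the Gibbs state at inverse temperature $\beta$, and $\langle\cdot\rangle_{\Lambda,\infty}$ for the ground state.
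\end{defin}
The ground state is unique, as recalled in Section \ref{sec:xxz}. The first sum is invariant under rotations around the third axis, and only the boundary term breaks this symmetry.

\begin{theo}\label{th:xxz}
Let $d\geq 2$ and $\rho\in(0,1]$. There exists $K(d,\rho)$ with the following property. Assume that $S\geq K$, and that $\rho\leq J_{xy}\leq 1$ and $|\Delta_{xy}|\leq 1-\rho$ for every bond. Assume also that either
\begin{itemize}
\item[(a)] $d\geq 3$ and $K/S^2\leq\beta<\infty$, or
\item[(b)] $\beta=\infty$.
\end{itemize}
Then for every finite $\Lambda\subset\Z^d$ and every $z\in\Lambda$,
\[
\langle S^1_z\rangle_{\Lambda,\beta}\geq \frac S3 .
\]
\end{theo}
Letting $\Lambda$ increase to $\Z^d$ thus gives equilibrium states that are not invariant under rotations. We do not reach small weights in Theorem \ref{th:walk}, or small spins in Theorem \ref{th:xxz}.

\section{The proof}
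\subsection{A few general results on networks}

The simple walk on a network is the Markov chain which, on reaching $v\in V$, continues along a uniformly chosen edge with tail $v$. It stops when it reaches $\partial$. The first lemma says that the absence of loops exactly compensates for the lack of replacement.

\begin{lem}\label{lem:best}
Consider a network that has a pairing without loops, and choose such a pairing uniformly. Then the simple walk stops almost surely. For every source $e$ and every sink $e'$, the probability that the strand of $e$ ends with $e'$ equals the probability that the simple walk started with $e$ ends with $e'$.
\end{lem}
\begin{proof}
Let $\sigma$ be uniform among all pairings. Let $M$ be the $E\times E$ matrix with $M(e_1,e_2)=1$ if $e_2$ follows $e_1$ in $\sigma$, and $0$ otherwise. Its expectation $P$ is the transition matrix of the simple walk, seen as a chain on the edges.

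We claim that the expectation of any minor of $M$ is the corresponding minor of $P$. Group the rows by their head and the columns by their tail. Apart from zero rows and columns, $M$ becomes block diagonal. Its blocks are independent uniform permutation matrices, one for each $v\in V$. So it is enough to consider one block. For minors of order one the claim is the definition of $P$. A minor of order at least two has expectation zero, because exchanging two of its rows changes its sign but not its law. The corresponding minor of $P$ is also zero, because the block of $P$ has rank one.

Each minor of $I-M$ is a linear combination of minors of $M$, with fixed coefficients. Therefore
\[
\E[\det(I-M)]=\det(I-P)\quad\text{and}\quad \E[\operatorname{adj}(I-M)]=\operatorname{adj}(I-P).
\]
For $0<t<1$ we have $\det(I-tM)=\prod_\gamma(1-t^{|\gamma|})$, where $\gamma$ runs over the loops. Also, $(I-tM)^{-1}(e,e')$ equals $t^j$ if the strand of $e$ ends with $e'$ after $j$ steps, and $0$ if it ends elsewhere. Letting $t\to1$ we get
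\[
\det(I-M)=1_{\text{no loop}},\qquad \operatorname{adj}(I-M)(e,e')=1_{\text{no loop}}\,1_{\text{the strand of $e$ ends with $e'$}}.
\]
In particular $\det(I-P)>0$. As $P$ is substochastic, its spectral radius is then less than $1$, so the simple walk stops. The probability we are looking for is $(I-P)^{-1}(e,e')=\sum_{j\geq0}P^j(e,e')$, which is the claim.
\end{proof}

We need a way to say that some vertices are well connected to $\partial$ through open edges.
\begin{defin}
For $F\subset E$ and $f:V\cup\{\partial\}\to\mathbb{R}$, let
\[
\En_F(f)=\sum_{e\in F}\left(f(e^+)-f(e^-)\right)^2 .
\]
Let $O$ be the set of open edges. A finite family $(w_i)$ of points of $V\cup\{\partial\}$ is $\varepsilon$-grounded if $\sum_i f(w_i)^2\leq\varepsilon\,\En_O(f)$ for every $f$ with $f(\partial)=0$.
\end{defin}
The next lemma is the main probabilistic estimate. We write $\Theta=\max(\theta,1/\theta)$.

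\begin{lem}\label{lem:key}
Let $A$ be a set of $r\geq 1$ edges. Then
\[
\Prob_\theta\big(\text{all the edges of $A$ are closed and }(e^+)_{e\in A}\text{ is $\varepsilon$-grounded}\big)\leq\big(\Theta(2\varepsilon)^{1/4}\big)^r .
\]
The same bound holds with $(e^-)_{e\in A}$ in place of $(e^+)_{e\in A}$.
\end{lem}
\begin{proof}
Reversing all the edges and inverting all the bijections preserves $\Prob_\theta$, the set $O$ and $\En_O$. So it is enough to treat the heads. We may assume that $2\varepsilon\leq1$ and that no edge of $A$ touches $\partial$. Call $\mathcal{A}$ the event in the statement.

We condition on the loops that do not meet $A$, and remove them. We then replace each $e\in A$ by a sink with tail $e^-$ and a source with head $e^+$. These $2r$ new edges are called marked. Let $F_0$ be the resulting network. The pairings compatible with the conditioning correspond bijectively to the pairings of $F_0$ without loops. The number of loops that meet $A$ is between $0$ and $r$. So the conditional law has density at most $\Theta^r$ with respect to the uniform law $\mathbb{Q}$ on these pairings, and it is enough to show that $\mathbb{Q}(\mathcal{A})\leq(2\varepsilon)^{r/4}$.

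We reveal strands one at a time. At step $i$ we have a network $F_i$ with $r-i$ marked sources and $r-i$ marked sinks. Let $h_i(v)$ be the probability that the simple walk on $F_i$ started at $v$ ends with a marked sink. We set $h_i=0$ at $\partial$ and at the vertices that have no edge in $F_i$. We choose a marked source of $F_i$ whose head minimises $h_i$, call $p_i$ this minimum, and reveal the strand of this source. The step succeeds if the strand ends with a marked sink. In that case we remove the strand to get $F_{i+1}$, and otherwise we stop.

Given the past, the pairing of $F_i$ is uniform among those without loops. By Lemma \ref{lem:best}, step $i$ succeeds with conditional probability $p_i$.

Next we bound the energy of $h_i$. For an edge $e$ of $F_i$, let $u(e)=1$ if $e$ is a marked sink and $u(e)=h_i(e^+)$ otherwise. Then $h_i(v)$ is the mean of $u$ over the edges with tail $v$. Put $\Sigma=\sum_v n(v)h_i(v)^2$, with the degrees taken in $F_i$. We have
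\[
\sum_e u(e)h_i(e^-)=\sum_e h_i(e^-)^2=\Sigma,\qquad \sum_e u(e)^2=\Sigma+r-i,
\]
where the last equality uses null divergence. Hence
\begin{equation}\label{eq:energy}
\sum_{e\in F_i}\big(u(e)-h_i(e^-)\big)^2=r-i\leq r .
\end{equation}

Now suppose that $\mathcal{A}$ occurs. Each revealed strand is then a piece of a loop of the original network. So all the steps succeed, and no open edge is ever removed. Thus $O$ consists of unmarked edges of $F_i$, and \eqref{eq:energy} gives $\En_O(h_i)\leq r$. Since the heads are $\varepsilon$-grounded,
\[
\sum_{e\in A}h_i(e^+)^2\leq\varepsilon r .
\]
For $i<r/2$ more than $r/2$ marked sources remain, so $p_i\leq\sqrt{2\varepsilon}$. We have shown that on $\mathcal{A}$, each of the first $\lceil r/2\rceil$ steps satisfies $p_i\leq\sqrt{2\varepsilon}$ and succeeds. This has $\mathbb{Q}$-probability at most $(2\varepsilon)^{r/4}$.
\end{proof}

\subsection{Good and bad cubes}

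This part is deterministic. Each site of $\Z^3$ is either good or bad, and only finitely many are bad. All functions $g:\Z^3\to\mathbb{R}$ have finite support. For $Z\subset\Z^3$, let $\Gn_Z(g)$ be the sum of $(g(x)-g(y))^2$ over the bonds whose endpoints are both good and in $Z$. We write $\Gn=\Gn_{\Z^3}$.

\begin{defin}
Let $L=4801$ and $Q_n=\{x\in\Z^3:\ |x|_\infty<L^n/2\}$. An $n$-cube is a translate of $Q_n$ by a vector of $L^n\Z^3$. Two $n$-cubes are adjacent if they differ by a translation $\pm L^ne_i$. An $(n+1)$-cube is the union of $L^3$ $n$-cubes, called its children. It is bad if at least two of its children are bad, and good otherwise.

For a good cube $Q$ we define $g_Q$ by induction. It is $g(x)$ if $Q=\{x\}$, and otherwise it is the mean of $g_q$ over the good children $q$ of $Q$.
\end{defin}
We will use several times that the grid $\{1,\dots,L\}^3$ stays connected when one point is removed. In particular, the good children of a good cube form a connected set.

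\begin{lem}\label{lem:cubes}
Let $C_1=12L^3$ and $n\geq0$.
\begin{itemize}
\item[(i)] If $Q$ and $Q'$ are adjacent good $n$-cubes, then $(g_Q-g_{Q'})^2\leq8^{-n}\Gn_{Q\cup Q'}(g)$.
\item[(ii)] Let $Q$ be a good $(n+1)$-cube, and let $Z$ be $Q$ or the union of $Q$ and an adjacent cube. If $q$ is a good $n$-cube joined to a good child of $Q$ by a path of good $n$-cubes in $Z$, then $(g_q-g_Q)^2\leq C_18^{-n}\Gn_Z(g)$.
\end{itemize}
\end{lem}
\begin{proof}
Point (i) is clear for $n=0$. Assume that it holds for some $n$, and let $Z$ be as in (ii). Let $D$ be the sum of $(g_q-g_{q'})^2$ over the pairs of adjacent good $n$-cubes in $Z$. A bond is contained in $q\cup q'$ for at most six such pairs, so $D\leq6\cdot8^{-n}\Gn_Z(g)$. If $q$ and $q'$ are joined by a path of good $n$-cubes in $Z$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:osc}
(g_q-g_{q'})^2\leq2L^3D .
\end{equation}
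Averaging over the good children $q'$ of $Q$ proves (ii) for this $n$.

Now let $Z=Q\cup Q'$, where $Q$ and $Q'$ are adjacent good $(n+1)$-cubes. Their children form $L^2$ rows of length $2L$, parallel to the translation that sends $Q$ to $Q'$. At most two rows contain a bad child. Let $U$ and $U'$ be the sets of children of $Q$ and of $Q'$ that lie in the other rows, and let $m$ and $m'$ be the means of $g_q$ over $U$ and $U'$.

Each $q\in U$ is joined to its translate in $U'$ by $L$ steps in its row, and each row is used by $L$ elements of $U$. Hence
\[
(m-m')^2\leq \frac{L^2D}{|U|}\leq\frac{2D}{L}.
\]
At most $2L$ good children of $Q$ are outside $U$, so by \eqref{eq:osc}
\[
|g_Q-m|\leq\frac{2L}{L^3-1}\sqrt{2L^3D}\leq3\sqrt{2D/L},
\]
and the same bound holds for $|g_{Q'}-m'|$. Therefore
\[
(g_Q-g_{Q'})^2\leq \frac{98D}{L}\leq\frac{588}{L}\,8^{-n}\Gn_Z(g)\leq8^{-(n+1)}\Gn_Z(g),
\]
which is (i) for $n+1$.
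\end{proof}

We now define the sets over which the Peierls sum will run.
\begin{defin}
Select one child of $Q_{n+1}$, then two children of each selected cube, and so on down to single sites. We call $\Fa_n$ the collection of the sets of $2^n$ sites that can be obtained in this way.
\end{defin}
Fewer than $2^{n+1}$ cubes are selected, so $|\Fa_n|\leq L^{6\cdot2^n}$. The next lemma says that either the origin is well connected to infinity, or there is a set of bad sites in some $\Fa_n$ whose neighbours are jointly well connected to infinity.

\begin{lem}\label{lem:tree}
Let $C_0=100C_1$. At least one of the following holds.
\begin{itemize}
\item[(A)] The origin is good, and $g(0)^2\leq C_0\Gn(g)$ for every $g$.
\item[(B)] There exist $n\geq0$, a set $B\in\Fa_n$ of bad sites, and a good neighbour $x^*$ of each $x\in B$, such that $\sum_{x\in B}g(x^*)^2\leq C_0\Gn(g)$ for every $g$.
\end{itemize}
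\end{lem}
\begin{proof}
A bad $m$-cube contains at least $2^m$ bad sites, so there is none when $m$ is large. Moreover $g_{Q_m}\to0$, because it is a weighted mean of $g$ with weights at most $(L^3-1)^{-m}$.

Suppose first that no $Q_{m+1}$ has a bad child. Then every $Q_m$ is good, and Lemma \ref{lem:cubes}(ii) gives
\[
|g(0)|\leq\sum_{m\geq0}|g_{Q_m}-g_{Q_{m+1}}|\leq2\sqrt{C_1\Gn(g)} .
\]
So (A) holds.

Otherwise, let $n$ be the largest integer such that $Q_{n+1}$ has a bad child. The cubes $Q_m$ are good for $m\geq n+1$. Hence $Q_{n+1}$ has exactly one bad child $R$, which we select. Let $R^*$ be a child of $Q_{n+1}$ adjacent to $R$. It is good, and the same telescopic sum gives
\begin{equation}\label{eq:root}
|g_{R^*}|\leq2\cdot8^{-n/2}\sqrt{C_1\Gn(g)} .
\end{equation}

Suppose that we have selected a bad $(m+1)$-cube $Q$, together with an adjacent good cube $Q^*$. Among the good $m$-cubes of $Q\cup Q^*$, let $\mathcal{C}$ be the connected component that contains the good children of $Q^*$. Let $Y$ be the set of bad children of $Q$ adjacent to $\mathcal{C}$. We claim that $|Y|\geq2$.

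Assume instead that $|Y|\leq1$. A child of $Q$ that is outside $Y$ and adjacent to $\mathcal{C}$ is good, so it belongs to $\mathcal{C}$. There is at least one such child, since $L^2$ children of $Q$ face a child of $Q^*$. The children of $Q$ outside $Y$ form a connected set, so they all belong to $\mathcal{C}$. Then $Q$ has at most one bad child, which is a contradiction.

We select two elements of $Y$. For each of them, say $q$, we choose an adjacent cube $q^*\in\mathcal{C}$. By Lemma \ref{lem:cubes}(ii),
\begin{equation}\label{eq:step}
(g_{q^*}-g_{Q^*})^2\leq C_18^{-m}\Gn_{Q\cup Q^*}(g).
\end{equation}
Continuing down to $m=0$, we get a set $B\in\Fa_n$ of bad sites, each with a good neighbour $x^*$.

For $x\in B$, let $R_m(x)$ be the selected $m$-cube that contains $x$. Then
\[
g(x^*)=g_{R^*}+\sum_{m=0}^{n-1}\big(g_{R_m(x)^*}-g_{R_{m+1}(x)^*}\big).
\]
Each selected $(m+1)$-cube $Q$ contains $2^{m+1}$ sites of $B$, and a bond is contained in $Q\cup Q^*$ for at most seven such cubes. So \eqref{eq:step} yields
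\[
\sum_{x\in B}\big(g_{R_m(x)^*}-g_{R_{m+1}(x)^*}\big)^2\leq14\,C_14^{-m}\Gn(g).
\]
With \eqref{eq:root} and the triangle inequality in $\ell^2(B)$ we obtain
\[
\Big(\sum_{x\in B}g(x^*)^2\Big)^{1/2}\leq(2+2\sqrt{14})\sqrt{C_1\Gn(g)}\leq\sqrt{C_0\Gn(g)},
\]
which is (B).
\end{proof}

\subsection{Frames}

To combine the two previous parts, we need the network to contain a thick copy of $\Z^3$. In the quantum model this copy will be random and will have defects.

\begin{defin}
A bundle is a set of $\kappa$ edges with the same tail and the same head. A frame of thickness $\kappa$ consists of:
\begin{itemize}
\item a finite set $\Gamma\subset\Z^3$ containing $0$, and a subset $\De\subset\Gamma$ of defective sites,
\item a hub $v_x\in V\cup\{\partial\}$ for each $x\in\Z^3$, with $v_x=\partial$ when $x\notin\Gamma$,
\item a family $\Bu_x$ of at most $40$ disjoint bundles for each $x\in\Gamma\setminus\De$.
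\end{itemize}
They must satisfy two conditions.
\begin{itemize}
\item[(F1)] If orientations are ignored, the bundles of $\Bu_x$ form a connected graph that contains the hubs of $x$ and of its six neighbours.
\item[(F2)] If $x\neq y$ and $x-y\in4\Z^3$, then $\Bu_x$ and $\Bu_y$ have no edge in common.
\end{itemize}
\end{defin}

\begin{prop}\label{prop:frame}
Let $\theta,\eta>0$. There exist $\kappa_0$ and $\delta_0\in(0,\eta]$ with the following property. Consider a random network with a frame of thickness $\kappa\geq\kappa_0$, such that
\[
\Prob(B\subset\De)\leq\delta_0^{|B|}\quad\text{for every finite }B\subset\Z^3 .
\]
Given the network and the frame, let the pairing have law $\Prob_\theta$. Let $p$ be the largest conditional probability of being closed among the edges incident to $v_0$. Then $\E[p]\leq\eta$.
\end{prop}
\begin{proof}
Call a bundle sound if at least half of its edges are open. A site $x$ is bad if $x\in\De$, or if $x\in\Gamma\setminus\De$ and some bundle of $\Bu_x$ is not sound. All other sites are good. We put
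\[
\varepsilon=10^5C_0/\kappa,\qquad\gamma=\Theta(2\varepsilon)^{1/4},
\]
and we take $\kappa_0$ large enough to have $80\gamma\leq1$.

Let $f$ be a function with $f(\partial)=0$, and let $g(x)=f(v_x)$. For $x\in\Gamma\setminus\De$, write $\En_x$ for the energy of $f$ on the open edges of $\Bu_x$. By (F2), $\sum_x\En_x\leq64\,\En_O(f)$. If $w$ and $w'$ are joined by a path of sound bundles of $\Bu_x$, then
\begin{equation}\label{eq:sound}
(f(w)-f(w'))^2\leq\frac{80}{\kappa}\,\En_x .
\end{equation}
By (F1), this applies to the hubs of two neighbouring good sites when one of them is in $\Gamma$. When neither is, both hubs are $\partial$. Hence
\begin{equation}\label{eq:compare}
\Gn(g)\leq\frac{480\cdot64}{\kappa}\,\En_O(f).
\end{equation}

We apply Lemma \ref{lem:tree}. In case (A), \eqref{eq:compare} shows that $v_0$ is $\varepsilon$-grounded. So Lemma \ref{lem:key} with $r=1$ gives
\[
\E[p]\leq\gamma+\Prob(\text{(B) holds}).
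\]

Fix $B\in\Fa_n$ and put $r=2^n$. We bound the probability that (B) holds with this set. The probability that $|B\cap\De|\geq r/2$ is at most $2^r\delta_0^{r/2}$. Suppose now that $|B\setminus\De|>r/2$, and let $x\in B\setminus\De$. The family $\Bu_x$ is connected, contains $v_{x^*}$, and has a bundle that is not sound. So it has such a bundle $b_x$, one endpoint $w_x$ of which is joined to $v_{x^*}$ by a possibly empty path of sound bundles. By (B), \eqref{eq:sound} and \eqref{eq:compare},
\[
\sum_{x\in B\setminus\De}f(w_x)^2\leq2C_0\Gn(g)+\frac{160\cdot64}{\kappa}\,\En_O(f)\leq\varepsilon\,\En_O(f).
\]
Thus the family $(w_x)$ is $\varepsilon$-grounded. We can find $B'\subset B\setminus\De$ with $|B'|\geq r/256$ such that the sites of $B'$ are congruent modulo $4$, and such that the points $w_x$, $x\in B'$, are all heads or all tails of their bundles.

Now condition on the network and the frame. Fix $B'$, the choice between heads and tails, and the bundles $(b_x)_{x\in B'}$, which are disjoint by (F2). There are $\kappa^{|B'|}$ ways to pick one edge in each bundle. If none of the bundles is sound, at least $(\kappa/2)^{|B'|}$ of these choices consist only of closed edges. We apply Lemma \ref{lem:key} to each choice and use Markov's inequality. The probability that no bundle is sound and that the endpoints are $\varepsilon$-grounded is then at most $(2\gamma)^{|B'|}$.

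There are at most $2^r$ choices for $B'$, two between heads and tails, and $40^{|B'|}$ for the bundles. Summing also over $B$ and $n$, we get
\[
\Prob(\text{(B) holds})\leq\sum_{n\geq0}(2L^6)^{2^n}\Big(\delta_0^{2^n/2}+2(80\gamma)^{2^n/256}\Big).
\]
This tends to $0$ as $\delta_0\to0$ and $\kappa\to\infty$, and so does $\gamma$.
\end{proof}

\subsection{The loops of the XXZ model}\label{sec:xxz}

We now build a network and a frame out of the quantum model, under the assumptions of Theorem \ref{th:xxz} on the couplings. We may assume that $z=0$. We write $k=2S$ and $\tau=M/k^2$, where $M$ is a constant to be chosen later. In case (a) we assume that $\beta>\tau$.

In case (b), the off-diagonal entries of $H_\Lambda$ in the $S^3$ basis are non-positive. The matrix is irreducible, since the exchange terms move spin to the boundary, where the field can change it. By the Perron--Frobenius theorem the ground state is unique and has positive coefficients. Let $\Phi$ be the product state with $S^1_x=S$ for all $x$, which also has positive coefficients. Then
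\begin{equation}\label{eq:ground}
\langle S_0^1\rangle_{\Lambda,\infty}=\lim_{N\to\infty}\frac{\langle\Phi,e^{-N\tau H_\Lambda}S_0^1e^{-N\tau H_\Lambda}\Phi\rangle}{\langle\Phi,e^{-2N\tau H_\Lambda}\Phi\rangle}.
\end{equation}
In this case we fix $N\geq1$ and write $\langle S_0^1\rangle$ for the ratio above. In case (a), $\langle S^1_0\rangle$ denotes the Gibbs expectation.

The following representation is that of \cite{Toth}, \cite{AN}, \cite{Nach} and \cite{Uel}. We realise the spin at $x$ as the sum of $k$ spins $\s$ of size $1/2$, restricted to the symmetric subspace. The projection $\mathsf{P}$ on the product of these subspaces is the average of the operators that permute the $k$ spins of each site. It commutes with $H_\Lambda$.

We work in the $\s^3$ basis. On two spins $1/2$, let $\mathsf{T}$ be the exchange operator. Let $\mathsf{Q}$ be the operator whose matrix element is $1$ when the two initial spins are opposite and the two final spins are opposite, and $0$ otherwise. On one spin let $\Pi=\frac12+\s^1$, all of whose entries are $1/2$. We have
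\[
\s^1\otimes\s^1+\s^2\otimes\s^2+\Delta\,\s^3\otimes\s^3=\frac{1+\Delta}4\,\mathsf{T}+\frac{1-\Delta}4\,\mathsf{Q}-\frac14 .
\]
So, up to an additive constant, $-H_\Lambda$ is a positive combination of operators $\mathsf{T}$, $\mathsf{Q}$ and $\Pi$.

Draw $k$ vertical time lines above each site. Expanding the exponential shows that $e^{-tH_\Lambda}$ is a constant multiple of the expectation of a time-ordered product of these operators. The product runs over a Poisson process $\omega$ of events of three kinds:
\begin{itemize}
\item crosses ($\mathsf{T}$), at rate $J_{xy}(1+\Delta_{xy})/4$ for each bond $\{x,y\}\subset\Lambda$ and each of its $k^2$ pairs of lines,
\item double bars ($\mathsf{Q}$), at rate $J_{xy}(1-\Delta_{xy})/4$ for the same pairs,
\item cuts ($\Pi$), at rate $J_{xy}k/2$ for each bond with $x\in\Lambda$, $y\notin\Lambda$ and each line of $x$.
\end{itemize}
In case (a), time is a circle of length $\beta$ and we insert $\mathsf{P}$ at the times $j\tau$ for $j\in\{0,1\}$. In case (b), time is the interval $[-N\tau,N\tau]$ and we insert $\mathsf{P}$ at the times $j\tau$ for $|j|<N$. Each insertion amounts to independent uniform permutations $\pi_{x,j}$ of the lines of the sites.

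The pair $(\omega,\pi)$ defines curves that run along the lines. At a cross, a curve changes line and keeps its direction in time. At a double bar, it changes line and reverses its direction. At an insertion, it follows the permutation. It ends at a cut, and in case (b) at the times $\pm N\tau$. Let $c$ be the number of cuts and $\ell$ the number of closed curves. The number of other curves is $c$ plus a constant.

Expanding the product in the $\s^3$ basis, we sum over configurations $\xi$ that give a sign to each line at each time. Read $+$ as upwards and $-$ as downwards. The configurations with a non-zero weight are then exactly the orientations of the curves, and each has weight proportional to $2^{-c}$. We call $\mathbf{P}$ the resulting law of $(\omega,\pi,\xi)$. Under $\mathbf{P}$, the law of $(\omega,\pi)$ has density proportional to $2^\ell$ with respect to the Poisson and uniform laws.

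\begin{defin}
The network of $(\omega,\xi)$ has a vertex $(x,j,u)$ for each $x\in\Lambda$, each insertion time $j\tau$ and each sign $u$. Its edges are the non-closed pieces obtained by cutting the curves at the insertions, oriented by $\xi$. An end of a piece is attached to $(x,j,u)$ if it lies above $x$ at time $j\tau$ with sign $u$. It is attached to $\partial$ if it lies at a cut. In case (b) we set $(x,\pm N,u)=\partial$.
\end{defin}
The number of lines of $x$ with sign $u$ is the same just before and just after an insertion. So this network has null divergence, and $\pi$ defines a pairing on it.

\begin{lem}\label{lem:rep}
Given $(\omega,\xi)$, this pairing has law $\Prob_1$. Moreover $2\langle S_0^1\rangle$ is the expected number of lines of $0$ which, just after time $0$, lie on an open edge.
\end{lem}
\begin{proof}
Given $(\omega,\xi)$, the permutations are independent, and each is uniform among those that preserve the signs. Such a permutation is a pair of bijections, one for each sign. This proves the first claim.

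For the second, write $\s^1=\Pi-\frac12$ for one of the spins at $0$. Inserting $\Pi$ just after time $0$ adds a cut. This multiplies the weight $2^\ell$ by $1/2$ if the cut falls on a closed curve, and by $1$ otherwise. So $\langle\s^1\rangle$ is half the probability that this point is on a non-closed curve. We then sum over the $k$ lines.
\end{proof}

It remains to find a frame. Two things can prevent this locally: too many events, or too few of the right kind.
\begin{defin}
Window $j$ is the time interval $(j\tau,(j+1)\tau)$, with $j=0$ in case (a) and $-N\leq j<N$ in case (b). The cell $(x,j)$ consists of the lines of $x\in\Lambda$ during window $j$. It is crowded if one of its lines carries at least two events, or if they carry more than $k/10$ events in total.

An event is silent if it changes the sign of no line. A bond $\{x,y\}\subset\Lambda$ is thin in window $j$ if there are signs $u,u'$ such that:
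\begin{itemize}
\item throughout the window, at least $3k/10$ lines of $x$ have sign $u$ and at least $3k/10$ lines of $y$ have sign $u'$,
\item in the window, fewer than $\kappa$ silent events of this bond involve a line of $x$ with sign $u$ and a line of $y$ with sign $u'$.
\end{itemize}
For a bond with $x\in\Lambda$ and $y\notin\Lambda$ the definition is the same, without the conditions on $y$.
\end{defin}

\begin{lem}\label{lem:rare}
Let $X$ be a Poisson variable of mean $\rho^2M/50$, and let
\[
\delta_1=e^{3dM/2}\,\frac{2d^2M^2+20dM}{k},\qquad\delta_2=4\,\Prob(X<\kappa).
\]
\begin{itemize}
\item[(i)] Consider $m$ distinct cells, no two of which are at neighbouring sites in the same window. They are all crowded with probability at most $\delta_1^m$.
\item[(ii)] Consider $m$ distinct pairs made of a bond and a window. They are all thin with probability at most $\delta_2^m$.
\end{itemize}
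\end{lem}
\begin{proof}
(i) We use the law of $(\omega,\pi)$. Fix a cell, and condition on $\pi$ and on the events that do not touch this cell. Let $Y$ be the number of events that touch it. Under the Poisson law, $Y$ has mean $\nu\leq2d\cdot\frac{k^2}{2}\tau=dM$, shared equally between the $k$ lines.

Adding an event changes $\ell$ by at most $1$. So the conditional law has density at most $2^Y/\E[2^{-Y}]=2^Ye^{\nu/2}$ with respect to the Poisson law. It is therefore at most $e^{3\nu/2}$ times the Poisson law with doubled intensity. Under the latter, the cell is crowded with probability at most
\[
\frac k2\Big(\frac{2\nu}k\Big)^2+\frac{20\nu}{k}.
\]
So the conditional probability that the cell is crowded is at most $\delta_1$. No event touches two of the $m$ cells, so we can apply this bound to each of them in turn.

(ii) Condition on $\pi$, on the signs of all the lines at all times, and on the events that are not silent. The possible silent events are the crosses between lines of equal sign, the double bars between lines of opposite sign, and the cuts. Any finite set of them can be added. Each cross or double bar leaves the weight unchanged, and each cut multiplies it by $1/2$. So the silent events form a Poisson process, whose rates are the original ones for these crosses and double bars, and half the original ones for the cuts.

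The first condition in the definition of a thin bond is determined by the conditioning. When it holds, the number of silent events in the second condition is a Poisson variable. Its mean is at least $\frac{\rho^2}4\big(\frac{3k}{10}\big)^2\tau$ for a bond inside $\Lambda$, and at least $\frac{\rho k}4\cdot\frac{3k}{10}\tau$ for a boundary bond. Both are at least $\rho^2M/50$. There are at most four choices of signs, and distinct pairs are conditionally independent.
\end{proof}

We identify $\Z^3$ with a set of pairs $(x,j)$ as follows:
\[
\begin{aligned}
&\text{case (a):}\quad(x_1,x_2,x_3)\mapsto\big((x_1,x_2,x_3,0,\dots,0),0\big),\\
&\text{case (b):}\quad(x_1,x_2,x_3)\mapsto\big((x_1,x_2,0,\dots,0),x_3\big).
\end{aligned}
\]
The lateral neighbours of $x$ are the sites $x\pm e_i$, with $i\leq3$ in case (a) and $i\leq2$ in case (b). Let $\Gamma$ be the set of these pairs with $x\in\Lambda$, and with $|j|<N$ in case (b). The hub of $(x,j)\in\Gamma$ is the vertex $(x,j,u)$, where $u$ is the majority sign of the lines of $x$ at time $j\tau$, with $u=+$ in case of a tie. We say that $(x,j)\in\Gamma$ is defective if one of the following holds:
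\begin{itemize}
\item the cell $(x,j)$ is crowded, or the cell $(y,j)$ is crowded for a lateral neighbour $y\in\Lambda$,
\item we are in case (b) and the cell $(x,j-1)$ is crowded,
\item a bond from $x$ to a lateral neighbour is thin in window $j$.
\end{itemize}

\begin{lem}\label{lem:xxzframe}
If $3k/10\geq\kappa$, these data can be completed into a frame of thickness $\kappa$ that depends only on $(\omega,\xi)$. If $\delta=13\sqrt{\max(\delta_1,\delta_2)}$ is at most $1$, then $\mathbf{P}(B\subset\De)\leq\delta^{|B|/64}$ for every finite $B$.
\end{lem}
\begin{proof}
Say that a sign $u$ is abundant in the cell $(x,j)$ if at least $2k/5$ lines of $x$ have sign $u$ at time $j\tau$. The majority sign is always abundant. Suppose that the cell is not crowded and that $u$ is abundant. Then at least $3k/10$ lines have sign $u$ and carry no event in the window. Each of them is an edge between $(x,j,u)$ and $(x,j+1,u)$. We choose $\kappa$ of them, and call this the vertical bundle of $(x,j,u)$. We call its tail and head the entrance and the exit of $(x,j,u)$.

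Let $(x,j)$ be non-defective, and let $y\in\Lambda$ be a lateral neighbour. Let $u$ be abundant in $(x,j)$ and $u'$ abundant in $(y,j)$. The bond is not thin, so at least $\kappa$ silent events join a line of $x$ with sign $u$ to a line of $y$ with sign $u'$. Each is the only event on its two lines in the window. It is a cross if $u=u'$, and a double bar if $u\neq u'$. In both cases it produces an edge from the entrance of $(x,j,u)$ to the exit of $(y,j,u')$. We choose $\kappa$ of these edges, and call this a lateral bundle. If $y\notin\Lambda$, the silent cuts give in the same way a lateral bundle from the entrance of $(x,j,u)$ to $\partial$.

The family of $(x,j)$ consists of all these lateral bundles, together with the vertical bundles of the abundant signs of $(x,j)$ and of the cells $(y,j)$. It is connected, and it contains the hubs of $(x,j)$ and of its lateral neighbours.

In case (b) we must also reach the two neighbours in time. The cell $(x,j)$ is not crowded, so the majority sign at time $(j+1)\tau$ is abundant in $(x,j)$. Hence the hub of $(x,j+1)$ is already in the family. The cell $(x,j-1)$ is not crowded either, so its majority sign $u$ is abundant in $(x,j)$. We add the vertical bundle of $(x,j-1,u)$, which joins the hub of $(x,j-1)$ to the family.

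This proves (F1), with at most $24+14+1$ disjoint bundles. All their edges lie in cells at distance at most $1$ from $(x,j)$, which gives (F2).

Finally, a set $B$ has a subset $B'$ of sites congruent modulo $4$ with $|B'|\geq|B|/64$. A site can be defective for at most $13$ reasons, each being a crowded cell or a thin bond. Fix one reason for each site of $B'$. At least half of these reasons are of the same kind, and they satisfy the assumptions of Lemma \ref{lem:rare}. So they all occur with probability at most $\max(\delta_1,\delta_2)^{|B'|/2}$. Summing over the reasons gives $\mathbf{P}(B\subset\De)\leq\delta^{|B'|}$.
\end{proof}

\subsection{Proof of the theorems}

Both theorems now follow from Proposition \ref{prop:frame}.

\begin{proof}[Proof of Theorem \ref{th:walk}]
After a translation we may assume that $0\in W$ is an endpoint of $e$. Suppose first that $G$ is directed, and take $k_0\geq2\kappa_0$. Between two neighbouring sites of $\Z^3$, at least $\kappa_0$ edges point in the same direction. We take $\Gamma=W\cap\Z^3$, $\De=\emptyset$ and $v_x=x$ for $x\in\Gamma$. We let $\Bu_x$ consist of one bundle for each of the six bonds at $x$. This is a frame of $G_W$, and Proposition \ref{prop:frame} gives the bound.

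If $G$ is undirected, orient each loop and each strand with an independent fair coin. The number of strands is half the number of half-edges at $\partial$, so it does not depend on the pairing. The probability of a pairing together with an orientation is therefore proportional to $(\theta/2)^{\ell}$. Given the orientation of the edges, we have a network whose pairing has law $\Prob_{\theta/2}$, and the closed edges are unchanged. So the directed case applies, with $\theta/2$ in place of $\theta$.

For the last claim, choose independent uniform bijections at all the vertices of $G$, and let $e$ be an edge with tail $0$. If $e$ lies on a finite loop, it is closed in $G_W$ for all large $W$. So this has probability at most $\eta$.

The walk without replacement can be realised by following the bijections at the vertices other than $0$, and choosing a uniform unused edge at $0$. By null divergence it can only stop at $0$, after using all the edges with tail $0$. If $e$ is not on a finite loop, its forward orbit is infinite and visits $0$ finitely many times. So some edge with tail $0$ starts a path that never returns to $0$, and the walk cannot stop. It uses each edge at most once, so it visits each vertex finitely many times.
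\end{proof}

\begin{proof}[Proof of Theorem \ref{th:xxz}]
Let $\kappa=\kappa_0$ and $\delta_0$ be given by Proposition \ref{prop:frame} with $\theta=1$ and $\eta=1/12$. We choose $M$ large enough to have $13\sqrt{\delta_2}\leq\delta_0^{64}$. We then choose $K\geq M$ such that $3k/10\geq\kappa$ and $13\sqrt{\delta_1}\leq\delta_0^{64}$ for all $k\geq2K$. These choices depend only on $d$ and $\rho$. In case (a) we have $\beta\geq4K/k^2>\tau$, as required.

By Lemmas \ref{lem:rep} and \ref{lem:xxzframe}, the assumptions of Proposition \ref{prop:frame} hold. So $\E[p]\leq1/12$, and also $\mathbf{P}(0\in\De)\leq1/12$.

If $0\notin\De$, the cell $(0,0)$ is not crowded. At least $k/2-k/10=2k/5$ of its lines then have the majority sign and carry no event. Each of them is an edge incident to the hub $v_0$, so it is open with conditional probability at least $1-p$. By Lemma \ref{lem:rep},
\[
\langle S_0^1\rangle\geq\frac12\cdot\frac{2k}5\,\E\big[1_{0\notin\De}(1-p)\big]\geq\frac k5\cdot\frac56=\frac S3 .
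\]
This proves case (a). In case (b) the bound does not depend on $N$, and we conclude with \eqref{eq:ground}.
\end{proof}

\end{document}
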